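# Bombieri–De Giorgi–Miranda type theorems for minimal graphs in sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the area functional $\int|Du+F|+\int Hu$ for graphs in a sub-Riemannian manifold of corank one. Under the assumption that $dF$ has rank at least four, we prove an interior gradient estimate which is uniform along the Riemannian approximation. We deduce that every local minimizer of bounded variation is locally Lipschitz, without any condition on its boundary values. In particular, area-minimizing $t$-graphs in the Heisenberg group $\mathbb H^n$ are locally Lipschitz for all $n\ge2$. When the rank is two, as in $\mathbb H^1$, minimizers may be discontinuous.

## Introduction

The regularity of minimal hypersurfaces is much less understood in sub-Riemannian geometry than in Riemannian geometry, because the horizontal area is not an elliptic functional. A basic setting for this problem is the following. Let $F$ be a smooth vector field on an open set $\Omega\subset\mathbb R^m$. We give $\Omega\times\mathbb R$ the sub-Riemannian structure with orthonormal frame $X_i=\partial_i-F_i\partial_t$. Then
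$$[X_i,X_j]=-\omega_{ij}\partial_t,\qquad \omega_{ij}=\partial_iF_j-\partial_jF_i .$$
For $m=2n$ and $F(x,y)=(-y,x)$, this is the Heisenberg group $\mathbb H^n$.

This paper concerns the graphs $t=u(x)$, called $t$-graphs, which minimize
$$\mathcal F(u;\Omega)=|Du+F|(\Omega)+\int_\Omega Hu\,dx. \tag{0.1}$$
The first term is the horizontal area, and $H$ is the prescribed mean curvature. The Euler–Lagrange equation is degenerate at every point. It is usually approximated by
$$\operatorname{div}\frac{\nabla u+F}{\sqrt{\varepsilon^2+|\nabla u+F|^2}}=H,\tag{0.2}$$
the prescribed mean curvature equation of the Riemannian extension in which $X_1,\dots,X_m,\varepsilon\partial_t$ are orthonormal.

Minimal $t$-graphs were studied by Pauls [Pa] and by Cheng, Hwang, Malchiodi and Yang [CHMY]. Lipschitz minimizers were obtained by Cheng, Hwang and Yang [CHY] for regular boundary values on suitably convex domains, and in [PSTV] under the bounded slope condition. These results rest on the boundary data. For arbitrary minimizers in $\mathbb H^n$, Serra Cassano and Vittone [SV] proved local boundedness, and showed that for $n=1$ continuity may fail. Interior gradient estimates for (0.2) in $\mathbb H^n$ with fixed $\varepsilon$ were given by Pozuelo and Verzellesi [PV]. Estimates uniform in $\varepsilon$ appear in the recent work of Giovannardi and Verzellesi [GV], for graphs of the special form $\langle x,y\rangle+v(x)$ away from $x=0$. For intrinsic graphs with $n\ge2$, Capogna, Citti and Manfredini [CCM] proved smoothness of vanishing viscosity solutions, assuming a Lipschitz bound.

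In Euclidean space, the interior regularity of minimal graphs comes from the gradient estimate of Bombieri, De Giorgi and Miranda [BDM]. Our purpose is to establish its counterpart for (0.1). As far as we know, it was open for $n\ge2$ whether a minimizing $t$-graph in $\mathbb H^n$ is even continuous.

The idea comes from Dong's Eells–Sampson type theorems for subelliptic harmonic maps [Do]. Dong writes a Bochner formula for the energy density of a Riemannian extension, and recovers the vertical derivative from the skew-symmetric part of the horizontal Hessian (formulas (3.17) and (5.35) there). We carry this out on the graph itself. Its horizontal tangent space is a hyperplane that is not known in advance, so the torsion $\omega$ must survive restriction to every hyperplane. This means $\operatorname{rank}\omega\ge4$. The bracket generating property along hypersurfaces also underlies [CCM] and the strong maximum principle of [CCHY]. Writing $P_e=I-e\otimes e$, we use it in the quantitative form
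$$|P_e\,\omega P_e|\ge\kappa>0\ \text{ for all unit }e,\qquad |F|+|\nabla F|+|\nabla^2F|+|H|+|\nabla H|\le\Gamma. \tag{0.3}$$

The paper is organized as follows. In §1 we fix notation and give examples. In §2 we derive the commutation relation and the Bochner formula. In §3 the commutation relation yields a monotonicity formula and a Sobolev type inequality on graphs. In §4 it is used again to show that the steep part of a graph has small area. This gives the following estimate.

**Theorem A.** *Let $F,H$ be smooth and satisfy (0.3) on the unit ball $B_1\subset\mathbb R^m$. Let $0<\varepsilon\le1$, and let $u$ be a smooth solution of (0.2) on $B_1$. Then*
$$|\nabla u(0)|\le\exp\Big(C+C\int_{B_1}|u|\,dx\Big).$$
*If $u\ge0$, then also $|\nabla u(0)|\le\exp(C+Cu(0))$. The constant $C$ depends only on $m,\kappa,\Gamma$, and not on $\varepsilon$.*

Since (0.1) is not strictly convex, it is not clear that a given minimizer is a limit of solutions of (0.2). In §5 we transfer the estimate to all minimizers by a duality argument.

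**Theorem B.** *Let $F$ be smooth with $\operatorname{rank}\omega\ge4$ at each point of $\Omega$, and let $H$ be locally Lipschitz. Then every local minimizer $u\in BV_{loc}(\Omega)$ of (0.1) is locally Lipschitz. For open sets $\Omega'\Subset\Omega''\Subset\Omega$ there is $C=C(F,H,\Omega',\Omega'')$ such that*
$$\|\nabla u\|_{L^\infty(\Omega')}\le\exp\Big(C+C\int_{\Omega''}|u|\,dx\Big).$$

The rank of $\omega$ is even, and Example 1.2 shows that rank two does not suffice. For Heisenberg groups we obtain

**Theorem C.** *Let $n\ge2$. Every $t$-graph in $\mathbb H^n$ that locally minimizes (0.1), with $H$ locally Lipschitz, is locally Lipschitz. If $H=0$ and $u$ is a local minimizer on the ball $B_R$ centered at the origin, then*
$$\|\nabla u\|_{L^\infty(B_{R/2})}\le R\exp\Big(C_n+C_nR^{-2n-2}\int_{B_R}|u|\,dx\Big).$$

The general scheme, a mean value inequality for the logarithm of the area element followed by an integral bound, is that of [BDM] and Trudinger [Tr]. The passage from monotonicity to a Sobolev inequality follows Michael and Simon [MS]. For tangential calculus and related inequalities in Carnot groups, see [DGN] and [Mo].

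## 1. Graphs in sub-Riemannian manifolds

Repeated indices are summed, matrices carry the Hilbert–Schmidt norm, and $B_r(y)$ is a Euclidean ball, with $B_r=B_r(0)$.

**Definition 1.1.** A function $u\in BV_{loc}(\Omega)$ is a *local minimizer* if $\mathcal F(u;O)\le\mathcal F(v;O)$ whenever $O\Subset\Omega$ is open, $v\in BV_{loc}(\Omega)$, and $v-u$ has compact support in $O$.

**Lemma 1.1.** *A skew-symmetric matrix $\omega$ has rank at least four if and only if $P_e\omega P_e\ne0$ for every unit vector $e$.*

*Proof.* The matrix $\omega-P_e\omega P_e$ has rank at most two, which proves necessity. If $\omega$ has rank at most two, then $\omega=e\otimes b-b\otimes e$ for some unit $e$ and some $b$, and $P_e\omega P_e=0$. ∎

Thus, on compact sets, the rank assumption gives the first inequality of (0.3) for some $\kappa>0$.

**Example 1.1.** On $\mathbb H^n$, the matrix $\omega/2$ is a constant orthogonal complex structure. Hence $|P_e\omega P_e|^2=8(n-1)$ for all $e$.

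**Example 1.2** (cf. [SV]). Let $F=(-x_2,x_1,0,\dots,0)$, $H=0$ and $\Omega=\{x_1>0\}$, so that $\omega$ has rank two. Put $u=x_1x_2+\gamma(x_2)$, where $\gamma$ is any nondecreasing function. Then $Du+F$ is a nonnegative measure times $e_2$. For a competitor $v$,
$$|Dv+F|(O)\ge e_2\cdot(Dv+F)(O)=e_2\cdot(Du+F)(O)=|Du+F|(O).$$
So $u$ is a local minimizer, and it may have jumps.

From now until the end of §4, $F,H,\varepsilon,u$ are as in Theorem A. Constants, including those in $O(\cdot)$, depend only on $m,\kappa,\Gamma$. Set
$$Y=\nabla u+F,\quad W=\sqrt{\varepsilon^2+|Y|^2},\quad N=Y/W,\quad w=\log W,\quad g=I-N\otimes N,$$
and $|\xi|_g^2=g_{ij}\xi_i\xi_j$. The matrix $S_{ij}=\partial_iY_j$ satisfies
$$S_{ij}-S_{ji}=\omega_{ij}.\tag{1.1}$$
Since $|Y|_g=\varepsilon|Y|/W\le1$, we have
$$|\nabla u|_g\le1+\Gamma.\tag{1.2}$$

We work on the steep part $U=\{x\in B_1:w>1\}$, where $2\le|Y|\le W\le2|Y|$. On $U$ put
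$$\nu=Y/|Y|,\quad P=P_\nu,\quad \delta f=P\nabla f,\quad Tf=|Y|^{-1}\nu\cdot\nabla f,\quad d\sigma=|Y|\,dx.$$
Here $\delta$ is the horizontal gradient along the graph, and $\sigma$ is the horizontal area. The field $T$ lifts to the tangent field $\partial_t+|Y|^{-1}\nu_iX_i$, so it is the vertical derivative along the graph. As $g=P+\varepsilon^2W^{-2}\nu\otimes\nu$, we have $|\delta f|\le|\nabla f|_g$.

Let $\eta$ be Lipschitz with compact support in $B_1$, let $\theta$ be Lipschitz on $\mathbb R$, and let $\tau$ be smooth. Testing $\operatorname{div}N=H$ with $\eta\,\theta(\tau)$ gives
$$\int\eta\,\theta'(\tau)\,N\cdot\nabla\tau\,dx=-\int\theta(\tau)\,(N\cdot\nabla\eta+\eta H)\,dx.\tag{1.3}$$
We use this together with
$$N\cdot Y\ge\max\{0,W-1\}\ \text{ on }B_1,\qquad N\cdot Y\ge|Y|/2\ \text{ on }U.\tag{1.4}$$

## 2. Commutation relations and a Bochner formula

Define
$$h=W^{-1}g^{1/2}Sg^{1/2},\qquad \Lambda=1+|h|+|\nabla w|_g.$$

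**Lemma 2.1.** *On $U$ we have $|\delta\nu|+|T\nu|+|\delta\log|Y||\le C\Lambda$. For every Lipschitz vector field $V$ with compact support in $U$,*
$$\Big|\int\delta_iV_i\,d\sigma\Big|\le C\int\Lambda|V|\,d\sigma.\tag{2.1}$$

*Proof.* We have $\delta_i\nu_j=(PSP)_{ij}/|Y|$ and $PSP=W\,PhP$, so $|\delta\nu|\le2|h|$. Also $\delta\log|Y|=W^2|Y|^{-2}\delta w$. By (1.1),
$$\nu_k\partial_k\nu_j=\delta_j\log|Y|+|Y|^{-1}\nu_k\omega_{kj}.\tag{2.2}$$
This proves the pointwise bounds. Using (2.2) and $\operatorname{div}\nu=\delta_j\nu_j$, we find
$$\partial_j(|Y|P_{ij})=-|Y|(\delta_j\nu_j)\nu_i-\nu_k\omega_{ki}.$$
Integration by parts in $\int|Y|P_{ij}\partial_jV_i\,dx$ gives (2.1). ∎

The next lemma is the analogue, on the graph, of the commutation relation (3.17) in [Do].

**Lemma 2.2.** *Let $A=P\omega P$ and $f\in C^2(U)$. Then*
$$A_{ij}\delta_i\delta_jf=-\tfrac12|A|^2\,Tf.\tag{2.3}$$
*If $\zeta$ is locally Lipschitz on $U$ and $\zeta\nabla f$ has compact support in $U$, then*
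$$\Big|\int\zeta\,Tf\,d\sigma\Big|\le C\int(|\delta\zeta|+\Lambda|\zeta|)\,|\delta f|\,d\sigma.\tag{2.4}$$

*Proof.* We compute
$$\delta_i\delta_jf=P_{ik}P_{jl}\partial_k\partial_lf-(\delta_i\nu_j)\,\nu\cdot\nabla f-\nu_j(\delta_i\nu_k)\partial_kf.$$
On contraction with $A_{ij}$, the first term vanishes by symmetry and the last because $A\nu=0$. By (1.1),
$$A_{ij}\delta_i\nu_j=A_{ij}S_{ij}/|Y|=|A|^2/(2|Y|).$$
This proves (2.3).

Put $\Theta=2A/|A|^2$, so that $Tf=-\Theta_{ij}\delta_i\delta_jf$. By (0.3) and Lemma 2.1, $|\Theta|\le C$ and $|\delta\Theta|\le C\Lambda$. With $V_i=\zeta\Theta_{ij}\delta_jf$ we have
$$\zeta\,Tf=\delta_i(\zeta\Theta_{ij})\,\delta_jf-\delta_iV_i,$$
and (2.4) follows from (2.1). ∎

Let $\Delta f=W^{-1}\operatorname{div}(Wg\nabla f)$.

**Lemma 2.3.** *On $U$,*
$$\Delta w\ge\tfrac14\Lambda^2-C,\qquad|\Delta u|\le C.\tag{2.5}$$
*The constant does not depend on $\kappa$.*

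*Proof.* Put $b_j=N_k\omega_{kj}$. Then $b\cdot N=0$, and so $gb=b$. From $\partial_iN_j=(Sg)_{ij}/W$ and (1.1),
$$N_i\partial_iN=g\nabla w+b/W.\tag{2.6}$$
Taking the divergence and using $\operatorname{div}N=H$, we get
$$\Delta w=|\nabla w|_g^2+\partial_iN_j\,\partial_jN_i+N\cdot\nabla H-\operatorname{div}(b/W).\tag{2.7}$$
Since $h-h^{\mathsf T}=W^{-1}g^{1/2}\omega g^{1/2}$,
$$\partial_iN_j\,\partial_jN_i=\operatorname{tr}(h^2)=|h|^2-\tfrac12|h-h^{\mathsf T}|^2\ge|h|^2-C.$$
Writing $I=g+N\otimes N$ and using (2.6), we find
$$\nabla N=g^{1/2}hg^{1/2}+N\otimes(g\nabla w+b/W),$$
so $|\nabla N|\le C\Lambda$. Moreover $|b\cdot\nabla w|\le|b|\,|\nabla w|_g$. Hence $|\operatorname{div}(b/W)|\le C\Lambda$, and (2.7) gives the first inequality.

By (2.6), $\Delta f=g_{ij}\partial_i\partial_jf-(HN+b/W)\cdot\nabla f$. Using $g_{ij}S_{ij}=HW$ and $\nabla u=Y-F$, we obtain
$$\Delta u=\varepsilon^2H/W+HN\cdot F+b\cdot F/W-g_{ij}\partial_iF_j,$$
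which is bounded on $U$. ∎

**Corollary 2.4.** *For $k\ge1$ and every Lipschitz $\eta$ with compact support in $B_1$,*
$$\int_{\{w>k\}}\eta^2\Lambda^2\,d\sigma\le C\int_{\{w>k\}}(\eta^2+|\nabla\eta|_g^2)\,d\sigma.\tag{2.8}$$

*Proof.* Let $\theta(w)=\min\{l(w-k)_+,1\}$ with $l>0$. Multiply the first inequality of (2.5) by $\eta^2\theta(w)W$ and integrate by parts. The term containing $\theta'\ge0$ has a favorable sign, so
$$\tfrac14\int\eta^2\theta\Lambda^2W\,dx\le\int\theta\,\big(C\eta^2+2|\eta|\Lambda|\nabla\eta|_g\big)W\,dx.$$
Apply Young's inequality and let $l\to\infty$. ∎

## 3. A Sobolev type inequality on graphs

Put $q=m+1$. For $x,y\in B_1$ and $\xi=x-y$, define
$$\tau_y(x)=u(x)-u(y)+\int_0^1F(y+s\xi)\cdot\xi\,ds,\qquad d(x,y)=|\xi|+|\tau_y(x)|^{1/2}.$$
Then $\tau_x(y)=-\tau_y(x)$. Stokes' theorem on a triangle gives
$$|\tau_y(x)+\tau_x(x')-\tau_y(x')|\le C|x-y|\,|x-x'|.$$
So $d$ is a continuous symmetric quasi-distance. We write $D_r(y)=\{x\in U:d(x,y)<r\}$.

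For fixed $y$, differentiation gives
$$\nabla\tau_y=Y-G,\qquad G_j(x)=\int_0^1s\,\xi_i\,\omega_{ij}(y+s\xi)\,ds.$$
In particular,
$$\xi\cdot G=0,\qquad G_j=\tfrac12\xi_i\omega_{ij}(y)+O(|\xi|^2),\qquad\partial_iG_j=\tfrac12\omega_{ij}(y)+O(|\xi|).\tag{3.1}$$

**Lemma 3.1.** *For $y\in U\cap B_{1/2}$,*
$$\sigma(D_r(y))\le Cr^q\quad(0<r\le\tfrac14),\qquad\liminf_{r\to0}r^{-q}\sigma(D_r(y))\ge c(m)>0.$$

*Proof.* In (1.3) take $\tau=\tau_y$ and $\theta(s)=\max\{-r^2,\min\{s,r^2\}\}$. Let $0\le\eta\le1$ be supported in $B_{2r}(y)$, equal to one on $B_r(y)$, with $|\nabla\eta|\le2/r$. As $|G|\le Cr$ there,
$$\int_{\{|\tau_y|<r^2\}}\eta\,N\cdot Y\,dx\le Cr^{m+1}.$$
The upper bound follows from (1.4).

The map $x\mapsto(P(y)\xi,\tau_y(x))\in\nu(y)^\perp\times\mathbb R$ is a diffeomorphism near $y$, with Jacobian $|Y(y)|$ at $y$. For small $r$, the local preimage of the cylinder $\{|\xi'|<r/4,\ |t|<r^2/4\}$ lies in $D_r(y)$. Its $\sigma$-measure is $1+o(1)$ times the volume of the cylinder. This gives the lower bound. ∎

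To obtain a monotonicity formula, we adapt the height $\tau_y$ to the normal. On $U$, let
$$z=\tau_y-(\nu\cdot\xi)(\nu\cdot G).$$

**Lemma 3.2.** *We have $|z-\tau_y|\le C|\xi|^2$ and*
$$|\delta z|\le C(|\xi|+\Lambda|\xi|^2),\qquad|\xi\cdot\delta z|\le C\Lambda|\xi|^3,\qquad|Tz-1|\le C\Lambda|\xi|.\tag{3.2}$$

*Proof.* The first assertion follows from (3.1). Since $\delta\tau_y=-PG$ and $\delta_i(\nu\cdot\xi)=(\delta_i\nu_j)\xi_j$, Lemma 2.1 gives
$$\delta_iz=-(PG)_i-(\nu\cdot\xi)(\delta_iG_j)\nu_j+O(\Lambda|\xi|^2).$$
This proves the bound for $|\delta z|$. By (3.1) and the skew-symmetry of $\omega$,
$$-\xi\cdot PG=(\nu\cdot\xi)(\nu\cdot G),\qquad \xi_i(\delta_iG_j)\nu_j=\nu\cdot G+O(|\xi|^2).$$
Hence the leading terms of $\xi\cdot\delta z$ cancel. Finally, $T\tau_y=1-\nu\cdot G/|Y|$, while $|T\xi|+|TG|\le C$ and $|T\nu|\le C\Lambda$. This proves the last bound. ∎

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
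$$\phi_r(\xi,z)=\chi(|\xi|^2/r^2)\,\chi(z^2/r^4),\qquad\Phi_r(x)=\phi_r(x-y,z(x)).$$
There is a constant $c_1\ge2$ such that $\Phi_r=1$ on $D_{r/c_1}(y)$ and the support of $\Phi_r$ in $U$ lies in $D_{c_1r}(y)$.

In the rest of this section, $\psi$ is a Lipschitz function with $0\le\psi\le1$ and compact support in $U\cap B_{1/2}$. We set
$$p=|\delta\psi|+\Lambda\psi,\qquad I(r)=r^{-q}\int\psi^2\Phi_r\,d\sigma,\qquad E(r)=r^{2-q}\int_{D_r(y)}p^2\,d\sigma.$$

**Lemma 3.3.** *For $y\in U\cap B_{1/2}$ and $c_1r\le\frac14$,*
$$-rI'(r)\le C\big(E(c_1r)^{1/2}+E(c_1r)\big).\tag{3.3}$$

*Proof.* Write $\Phi=\Phi_r$, $\phi=\phi_r$ and $D=D_{c_1r}(y)$. The vector $\partial_\xi\phi$ is a nonpositive multiple of $\xi$, so $P\xi\cdot\partial_\xi\phi\ge\xi\cdot\partial_\xi\phi$. Also $|\partial_\xi\phi|\le C/r$ and $|\partial_z\phi|\le C/r^2$. By (3.2), on $D$ we have
$$\begin{aligned}\xi\cdot\delta\Phi&\ge\xi\cdot\partial_\xi\phi-C\Lambda r,\\ T(z\Phi)&=\Phi+z\,\partial_z\phi+O(\Lambda r),\\ |\delta(z\Phi)|&\le C(r+\Lambda r^2).\end{aligned}$$
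Apply (2.1) to $V=\psi^2\Phi\,\xi$. Since $\delta_i\xi_i=m-1$, we get
$$\int\psi^2\big((m-1)\Phi+\xi\cdot\partial_\xi\phi\big)\,d\sigma\le C\int_Dr\psi p\,d\sigma.\tag{3.4}$$
Apply (2.4) to $\zeta=\psi^2$ and $f=z\Phi$. Since $\Lambda\psi\le p$, we get
$$\int\psi^2\big(\Phi+z\,\partial_z\phi\big)\,d\sigma\le C\int_D(r\psi p+r^2p^2)\,d\sigma.\tag{3.5}$$
Now $-r\partial_r\phi=\xi\cdot\partial_\xi\phi+2z\,\partial_z\phi$. Adding (3.4) to twice (3.5) yields
$$-rI'(r)\le Cr^{-q}\int_D(r\psi p+r^2p^2)\,d\sigma.$$
The Cauchy–Schwarz inequality, $\psi\le1$ and Lemma 3.1 give (3.3). ∎

**Theorem 3.4.** *There is $\mu_*>0$, depending only on $m,\kappa,\Gamma$, such that if $\mu:=\sigma(\{\psi>0\})\le\mu_*$, then*
$$\sigma(\{\psi=1\})\le C\mu^{2/q}\int(|\delta\psi|+\Lambda\psi)^2\,d\sigma.\tag{3.6}$$

*Proof.* Let $\psi(y)=1$. By Lemma 3.1, $\liminf_{r\to0}I(r)\ge c_0$ for a constant $c_0>0$. Put $R=(2\mu/c_0)^{1/q}$, so that $I(R)\le c_0/2$. If $\mu_*$ is small, we may integrate (3.3) over $(0,R)$ to obtain
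$$\frac{c_0}2\le C\int_0^{c_1R}\big(E(r)^{1/2}+E(r)\big)\frac{dr}r.$$
For a sufficiently small constant $c>0$, this rules out the inequality $E(r)\le c\,r^2/R^2$ holding on all of $(0,c_1R]$. Hence there is $r_y\le c_1R$ with
$$r_y^q\le CR^2\int_{D_{r_y}(y)}p^2\,d\sigma.$$

By the Vitali covering lemma for the quasi-distance $d$, there are countably many disjoint sets $D_{r_i}(y_i)$ of this kind such that the sets $D_{c_2r_i}(y_i)$ cover $\{\psi=1\}$. Here $c_2$ depends only on the quasi-triangle constant. We decrease $\mu_*$ so that $c_1c_2R\le\frac14$. Then Lemma 3.1 gives
$$\sigma(\{\psi=1\})\le C\sum_ir_i^q\le CR^2\int p^2\,d\sigma.\qquad∎$$

## 4. Interior gradient estimates

In the next two lemmas we subtract a constant so that $u(0)=0$. For $\frac12\le s\le1$, put $K_s=\{x:|x|<s/4,\ |u(x)|<s\}$.

**Lemma 4.1.** *There is $\bar\mu>0$, depending only on $m,\kappa,\Gamma$, with the following property. If $k\ge2$ and $\sigma(K_1\cap\{w>k\})\le\bar\mu$, then $w(0)\le k+1$.*

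*Proof.* We use De Giorgi's iteration. For $j\ge0$, let
$$s_j=\tfrac12+2^{-j-1},\qquad k_j=k+1-2^{-j},\qquad Z_j=K_{s_j}\cap\{w>k_j\},\qquad\mu_j=\sigma(Z_j).$$
Let $\eta_j$ be the product of a cutoff function of $|x|$ and a cutoff function of $u$, equal to one on $K_{s_{j+1}}$ and to zero outside $K_{s_j}$. By (1.2), we can arrange that $|\nabla\eta_j|_g\le C2^j$. Put
$$\psi_j=\eta_j\min\Big\{\frac{(w-k_j)_+}{k_{j+1}-k_j},1\Big\}.$$
Then $\psi_j$ has compact support in $U\cap B_{1/2}$, equals one on $Z_{j+1}$, and vanishes outside $Z_j$. Almost everywhere,
$$|\delta\psi_j|+\Lambda\psi_j\le C2^j(1+\eta_j\Lambda)\mathbf 1_{Z_j}.$$
By (2.8), the square of the left side has integral at most $C16^j\mu_j$. If $\bar\mu\le\mu_*$, Theorem 3.4 gives
$$\mu_{j+1}\le C16^j\mu_j^{1+2/q}.$$
For sufficiently small $\bar\mu$, this implies $\mu_j\to0$. The open set $K_{1/2}\cap\{w>k+1\}$ then has zero area, so it is empty. ∎

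It remains to find a level $k$ for which the hypothesis holds. In the Euclidean proof, one integrates the derivative of $w$ in the vertical direction along the graph. That derivative is not controlled by (2.8) uniformly in $\varepsilon$, and we replace it by horizontal ones through (2.4). Set
$$\mathcal A=\int_{B_{3/4}\cap\{u<u(0)+3\}}W\,dx.$$

**Lemma 4.2.** *For $k\ge4$, we have $\sigma(K_1\cap\{w>k\})\le C\mathcal A/k$.*

*Proof.* Let $f$ be a smooth nondecreasing function of $w$, equal to $0$ for $w\le k/2$ and to $1$ for $w\ge k$, with derivative at most $4/k$. Thus $|\delta f|\le4\Lambda/k$. Let $\eta\in C_c^\infty(B_{1/2})$ be a cutoff function equal to one on $B_{1/4}$. Put
$$\theta(s)=\max\{-2,\min\{s-1,0\}\},\qquad Z=B_{1/2}\cap\{u<1\}\cap\{w>k/2\}.$$
The Lebesgue measure of $Z$ is at most $e^{-k/2}\mathcal A$.

Use (1.3) with $\tau=u$ and with $\eta f$ in place of $\eta$. By (1.4), $N\cdot\nabla u\ge|Y|/2-\Gamma$ on $U$. Therefore
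$$\tfrac12\sigma(K_1\cap\{w>k\})\le\Big|\int\theta(u)\,\eta\,N\cdot\nabla f\,dx\Big|+Ce^{-k/2}\mathcal A.\tag{4.1}$$
The integral on the right equals $\int\zeta\,Tf\,d\sigma$, where $\zeta=\theta(u)\,\eta\,|Y|/W$. By (1.2) and Lemma 2.1, $|\zeta|\le2$ and $|\delta\zeta|\le C\Lambda$. Both $\zeta$ and $\delta\zeta$ vanish almost everywhere outside $B_{1/2}\cap\{u<1\}$. Hence (2.4) gives
$$\Big|\int\zeta\,Tf\,d\sigma\Big|\le\frac Ck\int_Z\Lambda^2\,d\sigma.\tag{4.2}$$

Finally, apply (2.8) at level $1$ to a product of cutoff functions of $x$ and of $u$, equal to one on $B_{1/2}\cap\{u<1\}$ and supported in $B_{3/4}\cap\{u<3\}$. By (1.2), this gives $\int_Z\Lambda^2\,d\sigma\le C\mathcal A$. The lemma follows from (4.1) and (4.2). ∎

*Proof of Theorem A.* Lemmas 4.1 and 4.2, with $k=4+C\mathcal A/\bar\mu$, give
$$w(0)\le C(1+\mathcal A).\tag{4.3}$$
This inequality is unchanged when a constant is added to $u$, so we drop the normalization $u(0)=0$.

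Use (1.3) with $\tau=u$ and a cutoff function $\eta$ equal to one on $B_{3/4}$. Note that $N\cdot\nabla u\ge W-1-\Gamma$. The choice $\theta(s)=s$ gives
$$\mathcal A\le C+C\int_{B_1}|u|\,dx.$$
If $u\ge0$, the choice $\theta(s)=-(u(0)+3-s)_+$ gives $\mathcal A\le C+Cu(0)$. Since $|\nabla u(0)|\le W(0)+\Gamma$, both estimates follow from (4.3). ∎

**Remark 4.1.** If $u$ solves (0.2) on $B_r(y)$, then $r^{-2}u(y+rx)$ solves it on $B_1$ with the data
$$r^{-1}F(y+rx),\qquad rH(y+rx),\qquad\varepsilon/r.$$
The new torsion is $\omega(y+rx)$. So Theorem A holds on $B_r(y)$ whenever $\varepsilon\le r$, with $C$ depending also on $r$.

## 5. Regularity of minimizers

### 5.1 The Riemannian Dirichlet problem

The following lemma is of classical type (cf. [CHY], [PV]). We include a proof because we need a radius that is independent of $\varepsilon$. The gradient bound uses the maximum principle in the manner of [Ko].

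**Lemma 5.1.** *Let $B\subset\mathbb R^m$, $m\ge3$, be a ball of radius $\rho$. Let $F,H,\varphi\in C^\infty(\overline B)$ with $\rho\sup|H|\le\frac12$, and let $0<\varepsilon\le1$. Then (0.2) has a solution $v\in C^\infty(\overline B)$ with $v=\varphi$ on $\partial B$.*

*Proof.* We apply the continuity method to the data $(\lambda F,\lambda H,\lambda\varphi)$, $0\le\lambda\le1$, starting from $v=0$. The linearized operator $\operatorname{div}(W^{-1}g\nabla\,\cdot\,)$ is invertible under Dirichlet conditions. For elliptic equations in divergence form with smooth data, a $C^1(\overline B)$ bound implies a $C^{1,\alpha}(\overline B)$ bound [GT, Theorem 13.2], and Schauder theory gives all higher bounds. So it suffices to bound $v$ in $C^1(\overline B)$.

In this proof, constants may depend on $\varepsilon$ and the data, but not on $\lambda$. We suppress $\lambda$, center $B$ at $0$, and form $W,g,w$ from $v$.

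Suppose $v-\varphi-K(\rho-|x|)$ has an interior maximum at $x$. Then $x\ne0$, because of the corner of $K|x|$. At $x$ we have $W\le K+C$. Since $\operatorname{tr}(gP_{x/|x|})\ge m-2$,
$$-\frac{K+C}{2\rho}\le HW=g_{ij}(\partial_i\partial_jv+\partial_iF_j)\le C-\frac{(m-2)K}{\rho}.$$
This is impossible for large $K$. Arguing also with $-v$, we get $|v-\varphi|\le K(\rho-|x|)$. This bounds $v$ in $B$ and $\nabla v$ on $\partial B$.

Next suppose $w+K'v$ has an interior maximum at a point where $W\ge3+2\sup|F|$. There $|\nabla v|\ge W/2$, and so $|\nabla v|_g^2\ge\varepsilon^2/4$. Also $\nabla w=-K'\nabla v$. Lemma 2.3, whose proof is pointwise, gives
$$0\ge\Delta(w+K'v)\ge K'^2\varepsilon^2/16-C-CK'.$$
This is impossible for large $K'$. Thus $W$ is bounded at a maximum point of $w+K'v$ in $\overline B$, and therefore everywhere. ∎

### 5.2 Lipschitz regularity

*Proof of Theorem B.* Constants now depend on $F,H,\Omega',\Omega''$. Put $M=1+\int_{\Omega''}|u|$. Choose $0<\rho_0\le1$ so that $\rho_0(1+\sup_{\Omega''}|H|)\le\frac12$ and $B_{2\rho_0}(x_0)\Subset\Omega''$ for all $x_0\in\Omega'$. Fix such an $x_0$. Choose $\rho\in(\rho_0/2,\rho_0)$ so that $B=B_\rho(x_0)$ satisfies $|Du|(\partial B)=0$.

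Compare $u$ with $(1-\eta)u$, where $\eta\in C_c^\infty(B_{2\rho_0}(x_0))$ is a cutoff function equal to one on $B_{\rho_0}(x_0)$. Since
$$D((1-\eta)u)+F=(1-\eta)(Du+F)+\eta F-u\nabla\eta,$$
minimality gives
$$|Du+F|(B)\le CM.\tag{5.1}$$

Let $u_j$ and $H_j$ be mollifications of $u$ and $H$. Then $H_j\to H$ uniformly on $\overline B$, with bounded gradients. Since $|Du|(\partial B)=0$, the two traces of $u$ on $\partial B$ agree, and $u_j\to u$ strictly in $BV(B)$. The trace is continuous under strict convergence [AFP, Theorem 3.88]. Hence
$$\int_B|\nabla u_j+F|\,dx\to|Du+F|(B),\qquad\int_{\partial B}|u_j-u|\to0.\tag{5.2}$$

Fix $V\in C_c^\infty(B_{\rho/2}(x_0);\mathbb R^m)$, and put $\phi=\operatorname{div}V$. Choose $s>0$ with $s(|\phi|+|\nabla\phi|)\le1$. By Lemma 5.1, there is a smooth solution $v_j$ of (0.2) on $\overline B$ with $\varepsilon=1/j$, right-hand side $H_j+s\phi$, and boundary values $u_j$. By convexity, $v_j$ minimizes the corresponding functional for these boundary values. Therefore
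$$\int_B\big(|\nabla v_j+F|+(H_j+s\phi)v_j\big)\le\int_B\big(|\nabla u_j+F|+(H_j+s\phi)u_j\big)+\frac{|B|}j.\tag{5.3}$$

Since $|H_j+s\phi|\le1/(2\rho)$, this implies
$$\int_B|\nabla(v_j-u_j)|\le2\int_B|\nabla u_j+F|+|B|+\frac1{2\rho}\int_B|v_j-u_j|.$$
As $v_j-u_j$ vanishes on $\partial B$, we also have
$$\int_B|v_j-u_j|\le\frac\rho m\int_B|\nabla(v_j-u_j)|.$$
With (5.1) and (5.2), we obtain $\int_B|v_j|\le CM$ for large $j$. Lemma 1.1, Theorem A and Remark 4.1 now give
$$|\nabla v_j|\le L:=e^{CM}\quad\text{on }B_{\rho/2}(x_0)\tag{5.4}$$
for large $j$. The number $L$ does not depend on $V$ or $s$.

The function equal to $v_j$ in $B$ and to $u$ outside $B$ is a competitor for $u$. Thus
$$\mathcal F(u;B)\le\mathcal F(v_j;B)+\int_{\partial B}|u_j-u|.$$
On the other hand, (5.2), (5.3) and the $L^1$ bound on $v_j$ give
$$\mathcal F(v_j;B)+s\int\phi v_j\le\mathcal F(u;B)+s\int\phi u+o(1).$$
Adding these inequalities and dividing by $s$, we find $\limsup_j\int\phi v_j\le\int\phi u$. By (5.4),
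$$-\int u\operatorname{div}V\le\liminf_{j\to\infty}\int V\cdot\nabla v_j\le L\int|V|.$$
Since $V$ is arbitrary, $Du$ is a bounded function on $B_{\rho/2}(x_0)$, with norm at most $L$. This proves the theorem. ∎

### 5.3 Heisenberg groups

*Proof of Theorem C.* The first assertion follows from Theorem B and Example 1.1. If $H=0$, then $R^{-2}u(Rx)$ is a local minimizer on $B_1$ for the same $F$. Apply Theorem B to it with $\Omega'=B_{1/2}$ and $\Omega''=B_{3/4}$. ∎

A minimizer of the relaxed Dirichlet problem considered in [SV] is a local minimizer. So we have

**Corollary 5.2.** *Let $n\ge2$, let $\Omega\subset\mathbb R^{2n}$ be a bounded Lipschitz domain, and let $\varphi\in L^1(\partial\Omega)$. With $F(x,y)=(-y,x)$, every minimizer in $BV(\Omega)$ of*
$$|Du+F|(\Omega)+\int_{\partial\Omega}|u-\varphi|$$
*is locally Lipschitz in $\Omega$.*

Taking $R=4(1+|x|)$ in Theorem C gives

**Corollary 5.3.** *Let $n\ge2$, and let $u$ be an entire area-minimizing $t$-graph in $\mathbb H^n$ with $|u(x)|\le a(1+|x|^2)$. Then $|\nabla u(x)|\le C(n,a)(1+|x|)$ almost everywhere.*

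**Remark 5.1.** Together with Example 1.2, Theorem C shows that all area-minimizing $t$-graphs in $\mathbb H^n$ are continuous if and only if $n\ge2$. We do not know whether they are of class $C^1$ in that case.
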